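\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fr}[1]{\mathfrak{#1}}

\begin{document}
\title[Stability of Rankin-Selberg local $\gamma$-factors]{Stability of Rankin-Selberg local $\gamma$-factors for symplectic groups: A short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
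Let $F$ be a $p$-adic field. We give a short local proof of the theorem of Deng and She that the Rankin-Selberg $\gamma$-factors of generic representations of $\GL_r(F)\times\Sp_{2m}(F)$ are stable under highly ramified twists. We evaluate the functional equation defining the local coefficient on one Howe vector in the induced representation. A support argument, which uses only the central character, confines every integral to a set where the two representations being compared give the same integrand. No Bessel functions, orbit spaces, reduction to supercuspidal representations, or earlier stability theorems are needed. The argument proves the stability of Shahidi's local coefficient for every maximal parabolic subgroup of a split semisimple group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb{Q}_p$ and $\psi$ a non-trivial additive character of $F$. Suppose that $P=MN$ is a maximal parabolic subgroup of a split group $G$ over $F$, and that $\pi$ is an irreducible admissible $\psi$-generic representation of $M(F)$. The Langlands-Shahidi method \cite{Sha90}, \cite{Sha10} attaches a local $\gamma$-factor to $\pi$ and to each constituent of the adjoint action of ${}^LM$ on ${}^L\fr n$. These factors are defined through the local coefficient $C_\psi(s,\pi)$, which is essentially their product.

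Deligne \cite{Del73} showed that, after a highly ramified twist, the local factors of a Weil group representation depend only on its dimension and determinant. The analytic counterpart, called stability, says that the $\gamma$-factors of a highly ramified twist of $\pi$ depend only on the central character of $\pi$. It is a standard input to proofs of functoriality and to comparisons of local factors.

Stability was proved for pairs of general linear groups by Jacquet and Shalika \cite{JS85}, and for the doubling factors of symplectic and orthogonal groups by Rallis and Soudry \cite{RS05}. Within the Langlands-Shahidi method, the usual approach starts from Shahidi's expression of the local coefficient as a Mellin transform of a partial Bessel function \cite{Sha02} and studies the asymptotics of that function. This has been done in a family of low-dimensional cases by Cogdell, Piatetski-Shapiro and Shahidi \cite{CPSS08}, for the exterior and symmetric squares by Cogdell, Shahidi and Tsai \cite{CST17}, and recently for the exterior cube of $\GL_6$ by Deng and She \cite{DS26}. It is also how Deng and She \cite{DS23} obtained the following result, which is the subject of this paper.

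\begin{thm}\label{thm:main}
For $i=1,2$, let $\sigma_i$ and $\tau_i$ be irreducible admissible $\psi$-generic representations of $\GL_r(F)$ and $\Sp_{2m}(F)$. Suppose that $\sigma_1\boxtimes\tau_1$ and $\sigma_2\boxtimes\tau_2$ have the same central character. Then for every sufficiently ramified character $\chi$ of $F^\times$, acting through the determinant of $\GL_r(F)$,
$$\gamma(s,(\sigma_1\times\tau_1)\otimes\chi,\psi)=\gamma(s,(\sigma_2\times\tau_2)\otimes\chi,\psi).$$
\end{thm}

There are other routes to Theorem \ref{thm:main}. One can transfer $\tau_i$ to $\GL_{2m+1}$ by \cite{CKPSS04} and apply \cite{JS85}. As recalled in \cite{DS26}, the stability of these factors also follows from the generalized doubling method of Cai, Friedberg and Kaplan \cite[Corollary 4.5, Lemma 7.3]{CFK22}, and from \cite[Appendix A]{AGIKMS}. These deductions rest on substantial theorems comparing Shahidi's factors with other local factors. The proof given here uses only the definition of the factors, the Bruhat decomposition, and congruence subgroups. Nothing in it is special to the symplectic group, and we will prove the following.

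\begin{thm}\label{thm:lc}
Let $G$ be a split connected semisimple group over $F$, $P=MN$ a standard maximal parabolic subgroup, and $\nu$ a non-trivial algebraic character of $M$. Let $\pi_1,\pi_2$ be irreducible admissible $\psi$-generic representations of $M(F)$ with the same central character. Then for every sufficiently ramified character $\chi$ of $F^\times$,
$$C_\psi(s,\pi_1\otimes(\chi\circ\nu))=C_\psi(s,\pi_2\otimes(\chi\circ\nu)).$$
\end{thm}

We do not know of an earlier proof of Theorem \ref{thm:lc} in this generality. A uniform argument is raised as a goal in \cite{DS23}.

The strategy is as follows. Near the identity, $\chi\circ\nu$ is described by a central element of $\fr m$, and the generic character is described by a regular nilpotent element of $\fr g$. We rescale the second to the size of the first. Their sum then defines a character $\theta$ of a very small congruence subgroup, and we take a $\theta$-eigenvector $f$ of small support in the induced representation. Its Whittaker functional is a volume. The image of $f$ under the intertwining operator is again a $\theta$-eigenvector, and this alone forces its support to lie near one point of the flag variety (Section \ref{sec:support}). A Bruhat decomposition of that point (Section \ref{sec:bruhat}) shows that its Whittaker functional involves only values that are the same for $\pi_1$ and $\pi_2$ (Section \ref{sec:howe}).

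Several ingredients are borrowed. Eigenvectors of congruence subgroups that approximate Whittaker vectors go back to Howe and to Rodier \cite{Rod75}. They were applied to stability by Baruch \cite{Bar95} and later by Zhang \cite{Zha15}, among others. Local coefficients were computed on test vectors coming from types by Jo and Krishnamurthy \cite{JK22}. The affine space $E+\fr b$ used in Section \ref{sec:bruhat} is Kostant's \cite{Kos78}, and the big cell argument there is a standard one from that theory. Thinking of an eigenvector as localized at a point of the Lie algebra is the viewpoint of the orbit method, as in \cite{NV21}. Our contribution is to choose the eigenvector according to $\chi$, so that both sides of the functional equation localize.

\section{Local coefficients and the Rankin-Selberg local $\gamma$-factors}\label{sec:lc}

Let $G$, $P=MN$ and $\nu$ be as in Theorem \ref{thm:lc}. We identify algebraic groups with their $F$-points, write Lie algebras in gothic letters, and denote the Killing form by $\langle\ ,\ \rangle$. Fix a splitting of $G$ with Borel subgroup $B=TU\subset P$ and simple roots $\Delta$. Let $\Delta_M$ be the set of simple roots of $M$ and $Z_M$ the center of $M$. Put $U_M=U\cap M$ and $B_M=B\cap M$. A bar denotes the opposite subgroup, so that $\bar P=M\bar N$.

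Let $\ell:U\to F$ be the sum of the simple root coordinates. Then
$$\ell(\exp X)=\langle E,X\rangle\quad(X\in\fr u),\qquad E=\sum_{\alpha\in\Delta}E_{-\alpha},\quad 0\ne E_{-\alpha}\in\fr g_{-\alpha},$$
and the generic character of $U$ is $\psi\circ\ell$. Put $E_M=\sum_{\alpha\in\Delta_M}E_{-\alpha}$.

Let $w_G$ and $w_M$ be the long elements of the Weyl groups of $G$ and $M$. Choose a representative $w$ of $w_Gw_M^{-1}$ compatible with $\psi$, that is, $\ell(wuw^{-1})=\ell(u)$ for $u\in U_M$. Then $M'=wMw^{-1}$ and $N'=w\bar Nw^{-1}$ form a standard parabolic subgroup $P'=M'N'$, and
$$wU_Mw^{-1}=U_{M'},\qquad \Ad(w)E_M=E_{M'}.$$

Let $\pi$ be an irreducible admissible $\psi$-generic representation of $M$, with central character $\omega_\pi$ and Whittaker functional $\lambda$. We abbreviate $\pi\otimes(\chi\circ\nu)$ to $\pi\otimes\chi$. Consider the normalized induced representations
$$\bar I(s,\pi)=\Ind_{\bar P}^G(\pi\otimes|\nu|^s),\qquad I(s,\pi)=\Ind_P^G(\pi\otimes|\nu|^s),$$
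on which $G$ acts by right translation $R$. We recall the facts that define the local coefficient (\cite{Sha81}, \cite[Chapters 3--5]{Sha10}).

\begin{enumerate}[(i)]
\item For $s$ in a half-plane, whose direction depends only on $\nu$, the integral $Jf(g)=\int_Nf(ng)\,dn$ converges absolutely and defines a $G$-map $J:\bar I(s,\pi)\to I(s,\pi)$.
\item For every $s$ there are Whittaker functionals $\bar\Lambda$ on $\bar I(s,\pi)$ and $\Lambda$ on $I(s,\pi)$. If $f$ is supported in the open cell $\bar PN$ and $h$ in the open cell $Pw^{-1}N'$, they are given by the compactly supported integrals
$$\bar\Lambda(f)=\int_N\lambda(f(n))\psi(-\ell(n))\,dn,\qquad \Lambda(h)=\int_{N'}\lambda(h(w^{-1}n))\psi(-\ell(n))\,dn.$$
\item There is a non-zero meromorphic function $D(s,\pi)$ such that
\begin{equation}\label{eq:FE}
\Lambda\circ J=D(s,\pi)\,\bar\Lambda .
\end{equation}
\end{enumerate}

This is the usual definition, translated by $w$. Indeed, $f\mapsto f(w^{-1}\,\cdot\,)$ identifies $\bar I(s,\pi)$ with the representation induced from $P'$ and $w(\pi\otimes|\nu|^s)$. It turns $J$ into the standard intertwining operator and $\bar\Lambda$ into the standard Whittaker functional, both formed with the representative $w^{-1}$. Thus $D(s,\pi)^{-1}$ is Shahidi's local coefficient for the data $(P',w\pi,w\nu)$. Another choice of compatible representatives or of measures changes it by a factor that depends only on the central character of the inducing representation. All data arise in the form $(P',w\pi,w\nu)$, so Theorem \ref{thm:lc} is equivalent to the assertion that
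\begin{equation}\label{eq:goal}
D(s,\pi_1\otimes\chi)=D(s,\pi_2\otimes\chi)\quad\text{for all sufficiently ramified }\chi.
\end{equation}

We now recall the $\gamma$-factors. Take the Levi subgroups $\GL_r\times\Sp_{2m}$ of $\Sp_{2r+2m}$ and $\GL_r$ of the split group $\SO_{2r}$. In both cases let $\nu$ be the determinant of $\GL_r$. The factors are defined by
\begin{equation}\label{eq:gamma}
\begin{aligned}
C^{\Sp}_\psi(s,\sigma\boxtimes\tau)&=\gamma(s,\sigma\times\tau,\psi)\,\gamma(2s,\sigma,\wedge^2,\psi),\\
C^{\SO}_\psi(s,\sigma)&=\gamma(2s,\sigma,\wedge^2,\psi);
\end{aligned}
\end{equation}
see \cite[Theorem 3.5]{Sha90} or \cite[Theorem 8.3.2]{Sha10}. For $r=1$ the exterior square factor is $1$ and the second line is not needed. Some sources put contragredients and $\psi^{-1}$ on the right of \eqref{eq:gamma}. This makes no difference, since those operations preserve the hypotheses of Theorem \ref{thm:main}.

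By \eqref{eq:gamma}, $\gamma(s,\sigma\times\tau,\psi)$ is a quotient of two local coefficients. In Theorem \ref{thm:main} we have both $\omega_{\sigma_1\boxtimes\tau_1}=\omega_{\sigma_2\boxtimes\tau_2}$ and $\omega_{\sigma_1}=\omega_{\sigma_2}$, so Theorem \ref{thm:lc} applies to the numerator and the denominator. Hence Theorem \ref{thm:main} follows from Theorem \ref{thm:lc}, and it remains to prove \eqref{eq:goal}.

\section{A Bruhat decomposition}\label{sec:bruhat}

Define $H\in\fr m$ by $\langle H,X\rangle=d\nu(X)$ for $X\in\fr m$. It is a non-zero element of $X_*(T)\otimes\mathbb{Q}$ and spans $\fr z=\mathrm{Lie}(Z_M)$. Since $P$ is maximal, the roots vanishing on $H$ are exactly those of $M$, and the stabilizer of $H$ in the Weyl group is the Weyl group of $M$. Fix $\beta\in F^\times$ and put
$$\xi=\beta H+E\ \in\ \beta H+E_M+\bar{\fr n}.$$

The algebra $\bar{\fr n}$ is graded by the eigenvalues of $\ad H$. On each graded piece, $\ad(\beta H+E_M)$ is a non-zero scalar plus a nilpotent operator, hence is invertible. Solving one piece at a time, we see that $\bar N$ acts simply transitively on $\beta H+E_M+\bar{\fr n}$. So there is a unique $\bar n_0\in\bar N$ with
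\begin{equation}\label{eq:n0}
\Ad(\bar n_0)\xi=\beta H+E_M .
\end{equation}

\begin{lem}\label{lem:point}
If $x\in G$ and $\Ad(x)\xi-\beta H$ is orthogonal to $\fr z+\fr n$, then $x\in P\bar n_0$.
\end{lem}

\begin{proof}
The hypothesis says that
$$\Ad(x)\xi\in\fr p\qquad\text{and}\qquad\langle\Ad(x)\xi,H\rangle=\beta\langle H,H\rangle.$$
The linear form $\langle\,\cdot\,,H\rangle$ on $\fr p$ is $P$-invariant, so these conditions depend only on $Px$. By the Bruhat decomposition we may assume that $x=v\bar u$, with $v$ normalizing $T$ and $\bar u\in\bar U$. We have $\Ad(\bar u)\xi\in\beta H+\bar{\fr u}$, and root spaces are orthogonal to $\fr t$. The second condition therefore reads $\langle\Ad(v)H,H\rangle=\langle H,H\rangle$. The Killing form is invariant and is positive definite on $X_*(T)\otimes\mathbb{Q}$, so $\Ad(v)H=H$ and $v\in M$.

Thus $x\in P\bar N$, and we may assume that $x\in\bar N$. Then $\Ad(x)\xi$ lies in $(\beta H+E_M+\bar{\fr n})\cap\fr p=\{\beta H+E_M\}$, so $x=\bar n_0$.
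\end{proof}

The next proposition shows that $P\bar n_0$ lies in the open cell, and that the torus part of its representative there is central in $M$.

\begin{prop}\label{prop:bruhat}
There exist $n_0\in N'$ and $\bar u_0\in\bar U$ such that
$$w^{-1}n_0\in P\bar n_0\qquad\text{and}\qquad w^{-1}n_0\in Z_MU\bar u_0 .$$
\end{prop}

\begin{proof}
Write $w\bar n_0=\bar u\,a\,u$ with $\bar u\in\bar U$, $u\in U$, and $a$ normalizing $T$. Put $H'=\Ad(w)H$, a central element of $\fr m'$. By \eqref{eq:n0},
\begin{equation}\label{eq:compare}
\Ad(a)\Ad(u)\xi=\Ad(\bar u^{-1})(\beta H'+E_{M'})\ \in\ \beta H'+E_{M'}+\bar{\fr n}'+[\bar{\fr u},\bar{\fr u}].
\end{equation}
The right side lies in $\bar{\fr b}$, while $\Ad(u)\xi\in E+\fr b$ has a non-zero component in $\fr g_{-\alpha}$ for every $\alpha\in\Delta$. So $a$ sends every simple root to a positive root, and $a\in T$. For $\alpha\in\Delta_{M'}$, the $\fr g_{-\alpha}$-components of \eqref{eq:compare} give $\alpha(a)^{-1}E_{-\alpha}=E_{-\alpha}$. Hence $a\in Z_{M'}$.

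Since $w^{-1}\bar Uw=N\bar U_M$, we obtain
$$w^{-1}u=(w^{-1}a^{-1}w)(w^{-1}\bar u^{-1}w)\,\bar n_0\in Z_MN\bar U_M\bar n_0 .$$
Write $u=u'n_0$ with $u'\in U_{M'}$ and $n_0\in N'$. As $w^{-1}u'w\in U_M$, it follows that $w^{-1}n_0\in Z_MU\bar U_M\bar n_0$. This gives both assertions.
\end{proof}

\section{The support of eigenvectors}\label{sec:support}

Let $\cO$ be the ring of integers of $F$ and $\varpi$ a uniformizer. Regard $G$ as a Chevalley group over $\cO$, with Lie algebra $\fr g_\cO$, and let $K_j$ be the kernel of $G(\cO)\to G(\cO/\varpi^j)$ for $j\geq1$. Each of these groups, and each of their $T$-conjugates $K$, has the Iwahori factorizations
\begin{equation}\label{eq:iwahori}
K=(K\cap\bar N)(K\cap M)(K\cap N),\qquad K\cap M=(K\cap U_M)(K\cap\bar B_M).
\end{equation}
In particular $N\cap\bar PK=N\cap K$ and $K\cap\bar P=(K\cap\bar N)(K\cap M)$. For large $j$, the exponential is a bijection $\varpi^j\fr g_\cO\to K_j$, compatible with the subgroups above. By the Campbell-Hausdorff formula there is a constant $e_0$ such that, for large $j$,
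\begin{equation}\label{eq:CH}
\log(kk')\equiv\log k+\log k'\pmod{\varpi^{2j-e_0}\fr g_\cO}\qquad(k,k'\in K_j).
\end{equation}

Fix an ideal $\fr a$ of $\cO$ on which $\exp$ converges. For a character $\chi$ of $F^\times$, the function $\chi\circ\exp$ is a character of $\fr a$. We can therefore write
$$\chi(\exp x)=\psi(\beta cx)\qquad(x\in\fr a),$$
where $c$ is a square and $\beta$ belongs to a fixed set of representatives for $F^\times/(F^\times)^2$. As the conductor of $\chi$ grows, $|c|$ tends to infinity. There are only finitely many $\beta$, so in proving \eqref{eq:goal} we may fix $\beta$. We use this $\beta$ in Section \ref{sec:bruhat}. From now on, ``for large $c$'' means for $|c|$ above a bound that does not depend on $\chi$ or $s$.

Given an integer $e$, define for large $c$
$$\Gamma=\exp(c^{-1}\varpi^{-e}\fr g_\cO),\qquad \theta(\exp(X/c))=\psi(\langle\xi,X\rangle)\quad(X\in\varpi^{-e}\fr g_\cO).$$
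Then $\Gamma=K_j$ with $j=-\mathrm{val}(c)-e$. The error in \eqref{eq:CH}, multiplied by $c$, lies in $\varpi^{j-e-e_0}\fr g_\cO$, so $\theta$ is a character of $\Gamma$ for large $c$. The form $\langle\xi,\,\cdot\,\rangle$ is zero on $\bar{\fr n}$, equals $\langle E,\,\cdot\,\rangle$ on $\fr u$, and equals $\beta\,d\nu$ on $\bar{\fr b}_M$. Hence, for large $c$,
\begin{equation}\label{eq:theta}
\theta=1\ \text{ on }\Gamma\cap\bar N,\qquad \theta=\psi(c\,\ell(\cdot))\ \text{ on }\Gamma\cap U,\qquad \theta=\chi\circ\nu\ \text{ on }\Gamma\cap\bar B_M .
\end{equation}
We call a section $h$ a \emph{$\theta$-eigenvector} if $h(gk)=\theta(k)h(g)$ for all $g\in G$ and $k\in\Gamma$.

\begin{prop}\label{prop:support}
Let $V\subset G$ be an open set with $PV=V$ and $\bar n_0\in V$. There is an integer $e$, depending only on $V$ and $\beta$, with the following property. For each $\pi$ and for large $c$, every $\theta$-eigenvector $h\in I(s,\pi\otimes\chi)$ vanishes outside $V$.
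\end{prop}

\begin{proof}
Since $G=PG(\cO)$, it suffices to show that $h$ vanishes on the compact set $\Omega=G(\cO)\setminus V$. By Lemma \ref{lem:point}, for each $x\in\Omega$ there is $Y\in\fr z\cup\fr n$ with
\begin{equation}\label{eq:separate}
\psi(\langle\Ad(x)\xi,Y\rangle)\ne\psi(\beta\langle H,Y\rangle).
\end{equation}
For fixed $Y$ this is an open condition on $x$. So finitely many $Y$ suffice for all of $\Omega$. Choose $e$ so that they all lie in $\varpi^{-e}\fr g_\cO$.

Let $x\in\Omega$, take one of these $Y$ satisfying \eqref{eq:separate}, and put $g=\exp(Y/c)$. Then $x^{-1}gx\in\Gamma$, so
$$h(gx)=\theta(x^{-1}gx)h(x)=\psi(\langle\Ad(x)\xi,Y\rangle)\,h(x).$$
On the other hand,
$$h(gx)=\psi(\beta\langle H,Y\rangle)\,h(x).$$
If $Y\in\fr n$, this holds because $g\in N$ and $\langle H,Y\rangle=0$. If $Y\in\fr z$, then $g\in\Gamma\cap Z_M$. The characters $\omega_\pi$, $|\nu|^s$ and $\delta_P$ are trivial on that group for large $c$, so $g$ acts by $\chi(\nu(g))=\psi(\beta\langle H,Y\rangle)$. Comparing the two formulas with \eqref{eq:separate} gives $h(x)=0$.
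\end{proof}

\section{Howe vectors in the induced representations}\label{sec:howe}

Let $\pi_1,\pi_2$ be as in Theorem \ref{thm:lc}, with Whittaker functionals $\lambda_1,\lambda_2$. Let $2\rho^\vee$ be the sum of the positive coroots. Write $c=y^2$ and put $t=2\rho^\vee(y)\in T$. Then $\alpha(t)=c$ for every $\alpha\in\Delta$, so
$$\ell(tut^{-1})=c\,\ell(u)\qquad(u\in U),$$
and conjugation by $t$ contracts $\bar U$ as $|c|\to\infty$. We make the following choices, in this order. Only the last concerns $\chi$.

\begin{enumerate}
\item Choose $v_i^0\in\pi_i$ with $\lambda_i(v_i^0)=1$, and $j_1\geq 1$ such that $K_{j_1}\cap M$ fixes $v_1^0$ and $v_2^0$.
\item Let $n_0,\bar u_0$ be as in Proposition \ref{prop:bruhat}. Choose $t_1\in T$ with $t_1\bar u_0t_1^{-1}\in K_{j_1}$, and put $K=t_1^{-1}K_{j_1}t_1$. Thus $\bar u_0\in K$ and $K\cap T=K_{j_1}\cap T$.
\item Put $V=Pw^{-1}n_0(K\cap N')$. This is an open subset of the open cell, and it contains $\bar n_0$ by Proposition \ref{prop:bruhat}. Take $e$ from Proposition \ref{prop:support}.
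\item Take $c$ so large that the conclusions of Section \ref{sec:support} hold for $\pi_1$ and $\pi_2$, and that
$$\Gamma\subset K,\qquad t(K\cap\bar B_M)t^{-1}\subset K_{j_1}.$$
The last inclusion holds for large $c$ because $K\cap\bar B_M=(K_{j_1}\cap T)(K\cap\bar U_M)$.
\end{enumerate}

Fix $s$ in a half-plane where $J$ converges for both $\pi_i\otimes\chi$, and put $\Pi_i=\pi_i\otimes\chi\otimes|\nu|^s$. Give $\Gamma\cap M$ volume $1$, and define the Howe vector
$$v_i=\int_{\Gamma\cap M}\theta(k)^{-1}\Pi_i(kt^{-1})v_i^0\,dk .$$
It satisfies $\Pi_i(k)v_i=\theta(k)v_i$ for $k\in\Gamma\cap M$.

\begin{lem}\label{lem:howe}
For $m\in K\cap M$, the number $\lambda_i(\Pi_i(tm)v_i)$ is independent of $i$. It equals $1$ when $m=1$.
\end{lem}

\begin{proof}
Put $W_i(m)=\lambda_i(\Pi_i(tmt^{-1})v_i^0)$. By \eqref{eq:iwahori}, write $m=u\bar b$ with $u\in K\cap U_M$ and $\bar b\in K\cap\bar B_M$. Since $\pi_i(t\bar bt^{-1})$ fixes $v_i^0$,
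$$W_i(m)=\psi(c\,\ell(u))\,\chi(\nu(\bar b)).$$
Thus $W_1=W_2$ on $K\cap M$. By \eqref{eq:iwahori} for $\Gamma$ and \eqref{eq:theta}, also $W_i=\theta$ on $\Gamma\cap M$. Both assertions now follow from
\[
\lambda_i(\Pi_i(tm)v_i)=\int_{\Gamma\cap M}\theta(k)^{-1}W_i(mk)\,dk.\qedhere
\]
\end{proof}

Let $f_i\in\bar I(s,\pi_i\otimes\chi)$ be the section supported on $\bar P\Gamma$ and given there by
$$f_i(\bar nmk)=\delta_{\bar P}(m)^{1/2}\theta(k)\,\Pi_i(m)v_i\qquad(\bar n\in\bar N,\ m\in M,\ k\in\Gamma).$$
It is well defined because $\Gamma\cap\bar P=(\Gamma\cap\bar N)(\Gamma\cap M)$, the character $\theta$ is trivial on the first factor, and the second acts on $v_i$ by $\theta$. By construction $f_i$ is a $\theta$-eigenvector. Define scalar functions on $G$ by
$$\Phi_i(g)=\lambda_i(f_i(tg)),\qquad \Psi_i(g)=\lambda_i(Jf_i(tg)).$$

\begin{prop}\label{prop:match}
We have $\Phi_1=\Phi_2$ on $K$, and $\Psi_1=\Psi_2$ on $Z_MUK$.
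\end{prop}

\begin{proof}
Let $g\in K$. If $g\notin\bar P\Gamma$, then $\Phi_1(g)=\Phi_2(g)=0$. Otherwise $g=\bar nmk$ with $k\in\Gamma\subset K$. Then $\bar nm\in K\cap\bar P$, so $m\in K\cap M$, and
$$\Phi_i(g)=\delta_{\bar P}(t)^{1/2}\theta(k)\,\lambda_i(\Pi_i(tm)v_i).$$
This is independent of $i$ by Lemma \ref{lem:howe}.

Next, for $g\in K$ and $n\in N$, the vector $f_i(tng)$ vanishes unless $n\in N\cap\bar PK=N\cap K$. Substituting $tnt^{-1}$ for $n$ in the definition of $J$ therefore gives
$$\Psi_i(g)=\delta_P(t)\int_{N\cap K}\Phi_i(ng)\,dn .$$
Hence $\Psi_1=\Psi_2$ on $K$. Finally, for $z\in Z_M$, $u\in U_M$ and $n\in N$,
\begin{equation}\label{eq:left}
\Psi_i(zung)=\delta_P(z)^{1/2}\,\omega_{\Pi_i}(z)\,\psi(c\,\ell(u))\,\Psi_i(g).
\end{equation}
Since $\omega_{\Pi_1}=\omega_{\Pi_2}$, the equality extends to $Z_MUK$.
\end{proof}

\section{Proof of Stability}

We keep the choices of Section \ref{sec:howe} and evaluate \eqref{eq:FE} on $R(t)f_i$:
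\begin{equation}\label{eq:final}
\Lambda(R(t)Jf_i)=D(s,\pi_i\otimes\chi)\,\bar\Lambda(R(t)f_i).
\end{equation}

The section $R(t)f_i$ is supported in $\bar P\Gamma t^{-1}\subset\bar PN$. On $N$, the function $\Phi_i$ is supported in $N\cap\Gamma$. By \eqref{eq:theta} and Lemma \ref{lem:howe}, it is given there by $\Phi_i(n)=\delta_{\bar P}(t)^{1/2}\psi(c\,\ell(n))$. Substituting $tnt^{-1}$ for $n$ in the integral for $\bar\Lambda$, we find
$$\bar\Lambda(R(t)f_i)=\delta_P(t)\int_N\Phi_i(n)\psi(-c\,\ell(n))\,dn=\delta_P(t)^{1/2}\vol(N\cap\Gamma).$$
This is non-zero and independent of $i$.

Since $J$ commutes with right translation, $Jf_i$ is a $\theta$-eigenvector. By Proposition \ref{prop:support} it is supported in $V=Pw^{-1}n_0(K\cap N')$. In particular $R(t)Jf_i$ is supported in the open cell $Pw^{-1}N'$. Put $z=t^{-1}w^{-1}tw$. For $\alpha\in\Delta_M$ the root $w\alpha$ is simple, so $\alpha(z)=c^{-1}c=1$. Thus $z\in Z_M$. The same substitution, together with $w^{-1}t=tzw^{-1}$, gives
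$$\Lambda(R(t)Jf_i)=\delta_{P'}(t)\int_{n_0(K\cap N')}\Psi_i(zw^{-1}n)\,\psi(-c\,\ell(n))\,dn .$$
For $n$ in the domain of integration, Proposition \ref{prop:bruhat} shows that
$$zw^{-1}n\in Z_MU\bar u_0K=Z_MUK .$$
By Proposition \ref{prop:match}, the integrand is independent of $i$.

It now follows from \eqref{eq:final} that $D(s,\pi_1\otimes\chi)=D(s,\pi_2\otimes\chi)$ for all $s$ in a half-plane. The lower bound on $|c|$ did not depend on $s$, so the two meromorphic functions are equal for all sufficiently ramified $\chi$. This proves \eqref{eq:goal}, and hence Theorem \ref{thm:lc}. By \eqref{eq:gamma}, Theorem \ref{thm:main} follows. \qed

\begin{remark}
The equality of central characters was used only after \eqref{eq:left}. Without it, write $w^{-1}n_0\in z_0U\bar u_0$ with $z_0\in Z_M$. The same proof gives
$$\frac{D(s,\pi_1\otimes\chi)}{D(s,\pi_2\otimes\chi)}=\frac{\omega_{\pi_1}(zz_0)}{\omega_{\pi_2}(zz_0)}$$
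for sufficiently ramified $\chi$. This has the shape of Deligne's formula \cite{Del73}, with the central character in place of the determinant.
\end{remark}

\end{document}
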